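\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HF}{{\sf HF}}
\newcommand{\one}{\mathbf 1}

\title{On the Gibbs states of the $6$-vertex model without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gibbs states of the symmetric six-vertex model with $\max\{a,b\}\le c$, without assuming any translation invariance.

When $a+b<c$, every Gibbs state of the height function with sublinear growth is a mixture of the periodic states constructed by Glazman and Peled. When $c\le a+b$, no such state exists. More generally, we find all Gibbs states of the six-vertex model that have a non-extremal asymptotic slope, and we show that every other extremal state has translates converging to a frozen state.

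The star--triangle relation is used to interpolate between the horizontal and the vertical translation, and a Mermin--Wagner argument shows that the interpolation is constant. Frozen regions are ruled out by combining cluster swapping with a quantitative form of Bernstein's theorem on saddle surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

A configuration of the six-vertex model orients the edges of the square grid so that two edges enter each vertex. The six local pictures form three pairs, with weights $a,b,c>0$, and the configurations are the gradients of an integer-valued height function on the faces; see~\cite{Bax}. We work in the range $\max\{a,b\}\le c$, where the heights are positively associated. It consists of two regimes:
\begin{itemize}
\item $a+b<c$, the whole \emph{antiferroelectric phase}, where the height function is localized~\cite{GP};
\item $\max\{a,b\}\le c\le a+b$, a part of the \emph{disordered phase}, where it is delocalized~\cite{GP,CPST,Lis,DKMO,GL}.
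\end{itemize}

Glazman and Peled~\cite{GP} classified the extremal \emph{periodic} Gibbs states of the height function for $a+b\le c$. These are indexed by the integers when $a+b<c$, and there are none when $a+b=c$. For edge orientations they classified the states with infinitely many alternating oriented circuits around the origin. They expected, but did not prove, that there are no other states of slope zero.

The aim of this paper is to remove the periodicity assumption. For the planar Ising model the corresponding statement is the theorem of Aizenman~\cite{Aiz} and Higuchi~\cite{Hig}; see~\cite{CDIV,GM} for the Potts and random-cluster models. Two features are new for a height function. It may have infinitely many infinite interfaces, and it has frozen states that are not periodic. We show that freezing is the only obstruction:
\begin{itemize}
\item Height function: a Gibbs state with a non-extremal slope exists only if $a+b<c$, and is then a mixture of the states of~\cite{GP}.
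\item Edge orientations: each non-extremal slope carries exactly one Gibbs state, except for slope zero when $a+b<c$, which carries two extremal ones. This confirms the expectation of~\cite{GP}.
\item Dichotomy: in both settings, every other extremal Gibbs state freezes at infinity.
\end{itemize}

The earlier classifications that we know of in this range assume periodicity or the presence of circuits. The closest is Sheffield's theory of ergodic gradient states~\cite{She}, which covers these weights (see~\cite[Section 13.4]{LT} and~\cite{Ryan}). The recent convergence results to the Gaussian free field~\cite{DKLM,ADHLM,OAI} concern particular states and are not used here.

\section{Results}

We identify the faces with the sites of $\Z^2$. Let $e_1,e_2$ be the basis vectors and $e_3=e_1+e_2$. We write $|\cdot|$ for the $\ell^1$ norm, $\Lambda_r(z)=z+[-r,r]^2$ and $\Lambda_r=\Lambda_r(0)$. Paths of sites use nearest-neighbour steps, and $*$-paths may also use diagonal steps.

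\subsection{Height function representation}

A \emph{height function} is a map $h\colon\Z^2\to\Z$ that changes by $\pm1$ along every edge and has $h(0)$ even. The \emph{plaquette} $\{z,z+e_1,z+e_2,z+e_3\}$ has weight $a$ if $h(z)\ne h(z+e_3)$, weight $b$ if $h(z+e_1)\ne h(z+e_2)$, and weight $c$ otherwise.

A probability measure $\mu$ is a \emph{Gibbs state for height functions} if, given $h$ outside any finite set, the law of $h$ is proportional to the product of the weights of the plaquettes meeting that set. It is \emph{extremal} if it is tail trivial, and \emph{periodic} if it is invariant under translations by $e_1+e_2$ and $e_1-e_2$. We say that
\begin{itemize}
\item $\mu$ has \emph{slope} $s\in[-1,1]^2$ if $h(z)=s\cdot z+o(|z|)$ almost surely as $|z|\to\infty$;
\item $\mu$ \emph{freezes at infinity} if, for some $i\in\{1,2\}$ and every $\ell\ge1$,
\[
\sup_z\big|\mu\big(h(z+\ell e_i)-h(z)\big)\big|=\ell .
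\]
\end{itemize}
In the second case, the gradients of some translates of $\mu$ converge to a law on the frozen configurations $\pm x+f(y)$ or $\pm y+f(x)$. Indeed, a first limit makes one row or column monotone. The parallel line at distance $k$ then has at most $k$ reversed steps, and a second limit along that direction removes them.

For $a+b<c$, let $\HF^{n,n+1}$ be the limit of the finite-volume measures with boundary values $n$ and $n+1$. By~\cite[Theorem 2]{GP}, the measures $\HF^{n,n+1}$, $n\in\Z$, are exactly the extremal periodic Gibbs states for height functions. By the same theorem there is no such state when $a+b=c$.

\begin{theorem}[Gibbs states: height functions]\label{thm:heights}
Let $\max\{a,b\}\le c$ and let $\mu$ be a Gibbs state for height functions. Assume that $\mu$ has a slope in $(-1,1)^2$, or that $\mu$ is extremal and does not freeze at infinity. Then $a+b<c$, and $\mu$ is a mixture of the states $\HF^{n,n+1}$, $n\in\Z$.
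\end{theorem}

The range of slopes is optimal. The point mass at any height function $\pm x+f(y)$ or $\pm y+f(x)$ is a Gibbs state, and this gives non-periodic states of every slope on the boundary of $[-1,1]^2$.

\subsection{Orientations of edges in the six-vertex model}

Edge orientations are height functions modulo even constants. A \emph{six-vertex Gibbs state} is a measure on these classes with the conditional laws above, where now one conditions on the heights outside a finite set modulo constants. The preceding definitions apply to such states. We call a state \emph{smooth} if it is the gradient of a Gibbs state for height functions.

When $a+b<c$, the gradients of $\HF^{0,1}$ and $\HF^{1,2}$ are the two distinct extremal flat states of~\cite[Corollary 2.1]{GP}.

\begin{theorem}[Gibbs states: six-vertex model]\label{thm:arrows}
Let $\max\{a,b\}\le c$.
\begin{enumerate}
\item Let $s\in(-1,1)^2$. If $s=0$ and $a+b<c$, the six-vertex Gibbs states of slope $s$ are the mixtures of the two flat states. Otherwise there is exactly one six-vertex Gibbs state of slope $s$, and it is extremal and periodic.
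\item Every extremal six-vertex Gibbs state not listed in item 1 freezes at infinity.
\end{enumerate}
\end{theorem}

For $c<a+b$ only, we use one further input: when $\max\{a,b\}\le c\le a+b$, there is an extremal six-vertex Gibbs state of slope zero that is not smooth. This is the delocalization theorem of Glazman and Lammers~\cite{GL}; see~\cite{Ryan} for this formulation.

\subsection{Overview of the proofs}

\paragraph{Periodicity (Sections~\ref{sec:layer} and~\ref{sec:MW}).} Star--triangle moves turn a sample $h$ into a second height function $h'=h\pm1$. The construction has a parameter $t\in[0,1]$, and gives $h'=h(\cdot+e_1)$ at $t=0$ and $h'=h(\cdot+e_2)$ at $t=1$. The influence of one site on another is bounded by a random walk that can be killed wherever $h$ is not frozen. The $t$-derivative of the law of $h'$ is a covariance with a discrete divergence, and it vanishes because $\Z^2$ is recurrent, as in the Mermin--Wagner theorem~\cite{MW}. Random star--triangle moves are an established tool; see~\cite{GrM,DLM,BP}, and~\cite{BB,NP} for related dynamics of the six-vertex model.

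\paragraph{Level lines of two copies (Section~\ref{sec:two}).} We prove that the difference of two independent samples is very unlikely to have many long level lines close together. This is a quantitative version of Sheffield's cluster swapping argument~\cite{She} (see also~\cite{LT}), and it uses the counting of Burton and Keane~\cite{BK}.

\paragraph{Absence of freezing (Section~\ref{sec:slope}).} The mean height satisfies an approximate maximum principle with respect to all planes. Bernstein's theorem says that a saddle graph of sublinear growth is a cylinder; see~\cite{Hopf}. We prove a finite-scale version, in which a frozen segment produces a long, straight and narrow ridge. Such a ridge contradicts Section~\ref{sec:two}.

\section{Monotonicity and concentration}\label{sec:mono}

From now on $a,b\le c=1$. Constants $C$ may depend on $a,b$ and on the states considered, and may change from line to line.

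Finite-volume measures are positively associated and stochastically increasing in the boundary values~\cite[Proposition 5.1]{GP}. The proof there is plaquette by plaquette, so it applies to any finite set and to a torus. We also use that a change of $h$ on $n$ sites changes its weight by a factor at most $C^n$, and that at most $2^n$ height functions agree outside these sites.

For a Gibbs state $\mu$ of either kind, put $m(z)=\mu(h(z)-h(0))$.

\begin{lemma}\label{lem:conc}
If $\mu$ is extremal, then for all $z\neq w$ and $r>0$,
\begin{equation}\label{eq:conc}
\mu\big(|h(w)-h(z)-m(w)+m(z)|\ge r\big)\le2e^{-r^2/(10|w-z|)}.
\end{equation}
For each $p\in[-1,1]^2$ there is a six-vertex Gibbs state $\pi_p$ with $m(z)=p\cdot z$ that satisfies~\eqref{eq:conc}. In particular, $\pi_p$ has slope $p$.
\end{lemma}

\begin{proof}
Consider first a finite volume. Put $d=|w-z|$, $D=h(w)-h(z)$, $A=\E[D\mid h(z)]$ and $B=\E[D\mid h(w)]$. Given $h(z)$, reveal the heights along a shortest path to $w$, as in~\cite{CEP}. By monotonicity, each step moves the conditional mean of $h(w)$ within an interval of length two. Hence $\E[e^{\lambda(D-A)}\mid h(z)]\le e^{\lambda^2d/2}$, and the same holds for $D-B$ given $h(w)$.

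Monotonicity also shows that $A$ is non-increasing in $h(z)$ and $B$ is non-decreasing in $h(w)$. The Jensen, FKG and Cauchy--Schwarz inequalities give
\[
\E e^{\lambda(A-\E D)}\le\E e^{\lambda A}\,\E e^{-\lambda B}\le\E e^{\lambda(A-B)}\le e^{2\lambda^2d}.
\]
So $\E e^{\lambda(D-\E D)}\le e^{5\lambda^2d/2}$. For extremal $\mu$ this passes to the limit by backward martingale convergence, and~\eqref{eq:conc} follows.

For $\pi_p$, take the model on the torus of side $2n$ with $h(z+2ne_i)=h(z)+k_i$, where $k_i$ is even, $|k_i|\le2n$ and $k_i/2n\to p_i$. The mean increments are linear by translation invariance, and the martingale bound applies after pinning $h(z)$. Take a subsequential limit. Its slope is $p$ by the Borel--Cantelli lemma.
\end{proof}

Suppose that $\mu$ is extremal and does not freeze at infinity. By subadditivity, $|m(z+\ell e_i)-m(z)|\le(1-1/C)\ell+C$. Then~\eqref{eq:conc} gives
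\begin{equation}\label{eq:NF}
\mu\big(h\text{ is monotone on }z,z+e_i,\dots,z+\ell e_i\big)\le Ce^{-\ell/C}\qquad(z\in\Z^2,\ i=1,2,\ \ell\ge1).
\end{equation}

Extend $m$ to $\R^2$ by bilinear interpolation. It is $1$-Lipschitz for $|\cdot|$.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $\mu$ be extremal, $f$ affine, and $A\subset\R^2$ compact of diameter at most $r$, with $r\ge2$. Then
\[
\max_A(m-f)\le\max_{\partial A}(m-f)+Cr^{0.6},
\]
and the same holds for $f-m$.
\end{lemma}

\begin{proof}
Let $p$ be the gradient of $f$. If $p\notin[-1,1]^2$, then $m-f$ is monotone along a coordinate direction and the claim is clear. Otherwise sample $h\sim\mu$ and $\tilde h\sim\pi_p$ independently. Let $\Gamma$ be the set of sites outside $A$ that are $*$-adjacent to a site of $A$. Condition on both samples outside $A$. For $z\in A\cap\Z^2$, monotonicity gives
\[
\E\big[\max\nolimits_\Gamma(h-\tilde h)-(h-\tilde h)(z)\big]\ge0 .
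\]
By~\eqref{eq:conc}, the left side is at most $\max_\Gamma(m-f)-(m-f)(z)+C\sqrt{r\log r}$. Rounding to sites costs a constant. The proof for $f-m$ is the same.
\end{proof}

\section{A second layer from the star--triangle relation}\label{sec:layer}

In this section and the next, $\mu$ is a Gibbs state of either kind that satisfies~\eqref{eq:NF}. For a six-vertex state, all observables are functions of height differences.

\subsection{The local rule}

For $t\in[0,1]$, let $(x_1,x_2)$ be the positive multiple of $(t,1-t)$ that solves
\[
x_1^2+x_2^2+\tfrac{1+a^2-b^2}{a}\,x_1x_2=b^2 .
\]
Put $x_3=a$, $y_1=(x_2+ax_1)/b$, $y_2=(x_1+ax_2)/b$ and $y_3=b$. Then $x_j\le1$, $x_1x_2\le\frac12$, and
\begin{equation}\label{eq:YB}
y_iy_k=x_j+x_ix_k\qquad\text{whenever }\{i,j,k\}=\{1,2,3\}.
\end{equation}

A \emph{second layer} is a function $h'$ that changes by $\pm1$ along edges and has $\sigma:=h'-h\in\{-1,1\}$. Let $W(z)$ and $W'(z)$ be the plaquette weights of $h$ and $h'$. For $i=1,2$, let $V_i(z)$ equal $x_i$ if $h'(z)\ne h(z+e_i)$, $y_i$ if $h(z)\ne h'(z+e_i)$, and $1$ otherwise.

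Over the plaquette at $z$, the two layers form a cube. Two opposite corners are $h'(z)$ and $h(z+e_3)$. The other six form a hexagon:
\[
(A_1,A_2,A_3)=(h'(z+e_2),h'(z+e_1),h(z)),\qquad (B_1,B_2,B_3)=(h(z+e_1),h(z+e_2),h'(z+e_3)).
\]
Here $A_i$ is adjacent to $B_k$ for $i\ne k$. The corner $h'(z)$ is adjacent to the $A_j$, and $h(z+e_3)$ is adjacent to the $B_j$. We have
\[
V_1(z)V_2(z)W'(z)=\prod_jx_j^{\one[h'(z)\ne B_j]}\,y_j^{\one[A_i\ne A_k]},
\]
where $\{i,k\}$ is the complement of $j$. The product $V_1(z+e_2)V_2(z+e_1)W(z)$ is given by the same formula with $A$ and $B$ exchanged and $h(z+e_3)$ in place of $h'(z)$.

The sum of the first product over $h'(z)$ equals the sum of the second over $h(z+e_3)$. This is the star--triangle relation, and there are three cases to check. If both triples are constant, both sums are $1+x_1x_2x_3$. If exactly one is constant, the identity is~\eqref{eq:YB}. If neither is, the exceptional entries have the same index $j$ and both sums are $x_jy_iy_k$. Call the common value $Z_z$ and, for $0<t<1$, put
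\begin{equation}\label{eq:kernels}
k_z=V_1(z)V_2(z)W'(z)/Z_z,\qquad \tilde k_z=V_1(z+e_2)V_2(z+e_1)W(z)/Z_z .
\end{equation}
Given the hexagon, the \emph{forward rule} samples $h'(z)$ from $k_z$, and the \emph{backward rule} samples $h(z+e_3)$ from $\tilde k_z$. The two rules are exchanged by swapping the layers and reflecting $\Z^2$ through a point.

Explicitly, $h'(z)$ is forced unless $A_1=A_2=A_3$. In that case, if the $B_j$ agree, then $h'(z)$ differs from them with probability $r_0$. If $B_j$ differs from the other two, then $h'(z)=B_j$ with probability $r_j$. Here
\[
r_0=\frac{x_1x_2x_3}{1+x_1x_2x_3},\qquad r_j=\frac{x_ix_k}{x_j+x_ix_k}.
\]
This description extends continuously to $t\in\{0,1\}$.

Both rules are stochastically increasing in the hexagon. Indeed, with $A$ fixed this follows from $x_j\le1$. If $A\le\hat A$ and $A\ne\hat A$, then every value allowed by $A$ is at most every value allowed by $\hat A$.

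Fix $h$. Write $\sigma_j=\sigma(z+e_j)$, and let $P_z(\sigma_1,\sigma_2,\sigma_3)$ be the probability that the forward rule gives $\sigma(z)=1$. Define
\[
(q_1,q_2,q_3)(z)=\begin{cases}(r_2,\ r_1,\ 1-r_1-r_2)&\text{if the plaquette of $h$ at $z$ has type $b$},\\ (r_0,\ r_0,\ r_3-r_0)&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:infl}
The $q_j(z)$ are non-negative. Their sum is $1$ at plaquettes of type $b$, and at most $1-1/C$ at the others, uniformly in $t$. For any two admissible triples,
\[
|P_z(\sigma_1,\sigma_2,\sigma_3)-P_z(\hat\sigma_1,\hat\sigma_2,\hat\sigma_3)|\le\sum_jq_j(z)\one[\sigma_j\ne\hat\sigma_j].
\]
\end{lemma}

\begin{proof}
We have $1-r_1-r_2=x_1x_2(1-a^2)/(b^2y_1y_2)\ge0$, and $r_3\ge r_0$ since $a\le1$. The sum $r_0+r_3$ is strictly increasing in $x_1x_2$, and would equal $1$ at $x_1x_2=1$. Since $x_1x_2\le\frac12$, the claims on the $q_j$ follow.

By the symmetry $h\mapsto-h$, assume $h(z+e_1)=h(z)+1$. For type $b$, admissibility means $\sigma_1\le\sigma_3\le\sigma_2$. On the four admissible triples, in increasing order, $P_z$ equals $0,\ r_1,\ 1-r_2,\ 1$. Thus $P_z=\sum_jq_j\one[\sigma_j=1]$.

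For the other types, $\sigma(z)=1$ is forced unless $\sigma_1=\sigma_2=-1$. For type $a$ we get $1-P_z=r_0\one[\sigma_1=\sigma_2=-1]$. For type $c$, the value $\sigma_3=-1$ forces $\sigma_1=\sigma_2=-1$, and
\[
1-P_z=r_0\one[\sigma_1=\sigma_2=-1]+(r_3-r_0)\one[\sigma_3=-1].\qedhere
\]
\end{proof}

\subsection{Loss of memory}

Given $h$, consider the walk that steps from $z$ to $z+e_j$ with probability $q_j(z)$, and is killed with the remaining probability. Let $T_z$ be the number of steps that it makes from $z$.

\begin{lemma}\label{lem:walk}
Let $h\sim\mu$. For every $t\in[0,1]$, $T_z$ is almost surely finite. Uniformly in $z$, and in $t$ in a compact subset of $(0,1)$,
\[
\Prob(T_z\ge n)\le C\exp(-n^{1/5}/C).
\]
\end{lemma}

\begin{proof}
Along a row or column of plaquettes of type $b$, the function $h$ is monotone. For $t\in\{0,1\}$ the walk moves along a column or row and dies at the first plaquette of another type. This plaquette exists by~\eqref{eq:NF}.

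Let $0<t<1$ and $\ell=\lceil n^{1/5}\rceil$. Outside an event of probability $Cn^2e^{-\ell/C}$, every $\ell$ consecutive plaquettes of a row in $\Lambda_{2n}(z)$ include one that is not of type $b$. Until it meets such a plaquette, the walk follows the homogeneous walk with step probabilities $(r_2,r_1,1-r_1-r_2)$. Here $r_1,r_2\ge1/C$, and $1-r_1-r_2$ is either identically zero or at least $1/C$.

By Stirling's formula, the homogeneous walk visits any given site within distance $\ell$ of its mean position at time $\ell^2$, in at most $2\ell^2$ steps, with probability at least $1/(C\ell^2)$. So in each period of $2\ell^2+1$ steps our walk dies with conditional probability at least $1/(C\ell^2)$. It survives $n$ steps with probability at most $C\exp(-n/(C\ell^4))$.
\end{proof}

Let $(U_z)$ be independent uniform variables. Set $\sigma\equiv1$ on the top and right sides of $\Lambda_n$, and fill the box by taking $\sigma(z)=1$ exactly when $U_z\le P_z$. Call the result $\sigma^{+,n}$, and let $\Prob_t^{+,n}$ be the law of the two layers. Define $\sigma^{-,n}$ and $\Prob_t^{-,n}$ in the same way, starting from $\sigma\equiv-1$.

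By monotonicity, $\sigma^{+,n}$ decreases and $\sigma^{-,n}$ increases with $n$. Iterating Lemma~\ref{lem:infl} gives
\[
\Prob\big(\sigma^{+,n}(z)\ne\sigma^{-,n}(z)\big)\le\Prob(T_z\ge n-|z|)\longrightarrow0 .
\]
The common limit is the unique second layer on $\Z^2$ that obeys the rule with the given $(U_z)$. Let $\Prob_t$ be the resulting law of $(h,h')$.

For a bounded local function $F$, the map $t\mapsto\E_tF(h')$ is continuous on $[0,1]$. Indeed, both $\E_t^{+,n}F(h')$ and the disagreement probability above are continuous in $t$. At $t=0$ the rule always gives $h'(z)=B_1$ when there is a choice, so $h(\cdot+e_1)$ obeys it. The case $t=1$ is similar. By uniqueness,
\begin{equation}\label{eq:ends}
h'=h(\cdot+e_1)\quad\Prob_0\text{-a.s.},\qquad h'=h(\cdot+e_2)\quad\Prob_1\text{-a.s.}
\end{equation}

Let $\N=\{0,1,\dots\}$. By construction, given $h$ and the values of $h'$ outside $z-\N^2$, the height $h'(z)$ follows the forward rule. The Gibbs property of $\mu$ gives the reverse statement.

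\begin{lemma}[Reversibility]\label{lem:rev}
Let $0<t<1$. Under $\Prob_t$, given $h'$ and the values of $h$ outside $z+e_3+\N^2$, the height $h(z+e_3)$ follows the backward rule.
\end{lemma}

\begin{proof}
Multiplying~\eqref{eq:kernels} over the plaquettes of $\Lambda_n$ gives
\[
V_{\rm NE}\prod W\prod k=V_{\rm SW}\prod W'\prod\tilde k .
\]
Here $V_{\rm NE}$ is the product of the $V_i$ along the top and right sides, and $V_{\rm SW}$ is the product along the other two sides.

Work under $\Prob_t^{+,n}$. Given $h$ on $\partial\Lambda_n$, the two layers have weight $\prod W\prod k$, restricted to the event $\mathcal A$ that $h=h'-1$ on the top and right sides. Condition on $h'$ and on $h$ along the bottom and left sides. On $\mathcal A$ this fixes $h$ on $\partial\Lambda_n$, as well as $V_{\rm NE}$, $V_{\rm SW}$ and $\prod W'$. So $h$ is generated by the backward rule, conditioned on $\mathcal A$.

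Since $h\ge h'-1$ always, $\mathcal A$ is decreasing in $h$. Since the backward rule is monotone, the conditional probability of $\mathcal A$ is a decreasing function of $h(z+e_3)$ once $h$ is fixed outside $z+e_3+\N^2$. Let $M$ be the mean of $h(z+e_3)$ under $\tilde k_z$. Then, for large $n$,
\[
\E_t^{+,n}\big[F\cdot(h(z+e_3)-M)\big]\le0
\]
for every bounded local $F\ge0$ that depends only on $h'$ and on $h$ outside the quadrant. Under $\Prob_t^{-,n}$ the opposite inequality holds. Both measures converge to $\Prob_t$, so equality holds there. Given the hexagon, $h(z+e_3)$ takes at most two values, and its mean determines its law.
\end{proof}

\section{Periodicity}\label{sec:MW}

\begin{proposition}\label{prop:per}
A Gibbs state of either kind that satisfies~\eqref{eq:NF} is periodic.
\end{proposition}

\begin{proof}
Let $t$ range over a compact subinterval of $(0,1)$. Define the bounded local variables
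\[
S_z=\partial_t\log k_z,\qquad \tilde S_z=\partial_t\log\tilde k_z,\qquad J_i(z)=\partial_t\log V_i(z).
\]
By~\eqref{eq:kernels}, the difference of the first two is a divergence:
\begin{equation}\label{eq:div}
D_z:=S_z-\tilde S_z=J_1(z)-J_1(z+e_2)+J_2(z)-J_2(z+e_1).
\end{equation}

\emph{Decay of correlations.} Let $F$ be a function of the two layers on a finite set $A$, with $|F|\le1$. We claim that
\begin{equation}\label{eq:decay}
|\E_t[S_zF]|+|\E_t[\tilde S_zF]|\le C\sum_{w\in A}\exp(-|z-w|^{1/5}/C).
\end{equation}
Condition on $h$ and on $h'$ outside $z-\N^2$. Then $S_z$ is a centred function of $h'(z)$. Run the forward rule from the two possible values of $h'(z)$, with the same uniform variables. By Lemma~\ref{lem:infl}, the results differ at $w$ with probability at most the probability that the walk from $w$ visits $z$. Lemma~\ref{lem:walk} now bounds the first term. The same bound holds under $\Prob_t^{+,n}$, uniformly in $n$.

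For the second term, use Lemma~\ref{lem:rev} and exchange the layers. The layer $h'$ also satisfies~\eqref{eq:NF}: if $h'$ is monotone on a segment, then $h$ has at most one reversed step there. This proves~\eqref{eq:decay}.

\emph{The derivative.} Let $F$ be a bounded local function of $h'$. In finite volume, $\frac{d}{dt}\E_t^{+,n}F=\sum_z\E_t^{+,n}[S_zF]$. By~\eqref{eq:decay} and dominated convergence, $\E_tF$ is absolutely continuous in $t$, with derivative $\sum_z\E_t[S_zF]$. Lemma~\ref{lem:rev} gives $\E_t[\tilde S_zF]=0$. So the derivative is
\begin{equation}\label{eq:der}
\sum_z\E_t[D_zF].
\end{equation}

\emph{The variance bound.} Put $G(z,w)=\E_t[D_zD_w]$. By~\eqref{eq:decay}, $|G(z,w)|\le C\exp(-|z-w|^{1/5}/C)$. By~\eqref{eq:div}, $\sum_{w\in\Lambda_n}D_w$ is a sum of $O(n)$ terms $\pm J_i$ located near $\partial\Lambda_n$. Applying~\eqref{eq:decay} to these terms gives $\sum_wG(z,w)=0$. Hence, for finitely supported $f$,
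\[
\E_t\Big(\sum_zf(z)D_z\Big)^2=-\frac12\sum_{z,w}G(z,w)(f(z)-f(w))^2\le C\sum_{|z-w|=1}(f(z)-f(w))^2 .
\]
Since $\Z^2$ is recurrent, there are such functions $f_n\colon\Z^2\to[0,1]$ that tend to $1$ pointwise and for which the right side tends to zero. By the Cauchy--Schwarz inequality, \eqref{eq:der} vanishes.

Thus $\E_tF$ is constant on $(0,1)$, and by continuity on $[0,1]$. By~\eqref{eq:ends}, $h(\cdot+e_1)$ and $h(\cdot+e_2)$ have the same law, so $\mu$ is invariant under translation by $e_1-e_2$. Reflection in a coordinate axis exchanges $a$ and $b$ and preserves~\eqref{eq:NF}. This gives invariance under $e_1+e_2$.
\end{proof}

\section{Level lines of two independent copies}\label{sec:two}

Let $h$ and $\tilde h$ be independent samples of finite-volume measures in a rectangle $\Lambda$, with arbitrary boundary conditions. The function $g=(h-\tilde h)/2$ is integer-valued and changes by at most one along edges. The estimates below apply to a pair of Gibbs states after conditioning outside $\Lambda$.

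\subsection{Swapping}

Consider a plaquette on which $g$ is odd along one diagonal and even along the other. We draw exactly one of its two diagonals, as follows.
\begin{itemize}
\item If the two even values differ, draw the odd diagonal.
\item If they agree, call the plaquette \emph{special}. The product of its weights in $h$ and $\tilde h$ is $1$ when the odd values agree, and $x^2$ when they differ, where $x\in\{a,b\}$ depends only on the direction of the odd diagonal. When the odd values agree, draw the odd diagonal with probability $1-x^2$, independently. In all remaining cases draw the even diagonal.
\end{itemize}
A special plaquette with its even diagonal drawn thus has weight $x^2$, whatever the odd values are.

A \emph{cluster} is a connected component of sites on which $g$ has a given parity, using nearest-neighbour edges and drawn diagonals. The function $g$ is constant on each cluster. By planarity, the adjacency graph of the clusters is a tree. Each finite cluster has a unique neighbour that surrounds it, its \emph{parent}.

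Let $O\subset\Lambda$ be an odd cluster whose parent has $g=l$. The \emph{sign} of $O$ is $g(O)-l$. The \emph{swap} at $O$ replaces $(h,\tilde h)$ by $(\tilde h+2l,h-2l)$ on $O$ and on all sites that $O$ surrounds. On this region $g$ becomes $2l-g$. The swap preserves the clusters and the sum $h+\tilde h$.

It also preserves the weight. If all corners of a plaquette lie in the region or in the parent, its two weights are exchanged. Any other plaquette that meets the region is special and has its even diagonal drawn. Consequently:
\begin{equation}\label{eq:signs}
\parbox{0.85\textwidth}{Given the orbit of the configuration under swaps, the signs of the odd clusters contained in $\Lambda$ are independent and uniform.}
\end{equation}

\subsection{Long level lines are sparse}

Let $K$ be a large integer and $\rho=\lceil\exp(K^9)\rceil$. Partition $\Z^2$ into $\rho\times\rho$ \emph{cells}. We use three definitions.
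\begin{itemize}
\item A site $z$ is \emph{steep} if, for some $l$, each of $\{g\le l\}$ and $\{g\ge l+30\}$ contains a path from $\Lambda_K(z)$ to $\partial\Lambda_{3\rho}(z)$.
\item A site $z$ is \emph{loose} if $|\tilde h(w)-\tilde h(z)|\le|w-z|-K^3$ for all $w\in\partial\Lambda_{K^4}(z)$.
\item A set $U$ is \emph{enclosed} if, for some even $k$, every site of $U+\Lambda_{3\rho}$ lies in a $*$-component of $\{g>k\}$ that is contained in $\Lambda$.
\end{itemize}

\begin{lemma}\label{lem:sparse}
For $K\ge C$ and every finite union of cells $U$,
\[
\Prob\big(U\text{ is enclosed, and at least $|U|/K$ of its sites are steep and loose}\big)\le Ce^{-|U|/(CK\rho^2)}.
\]
\end{lemma}

\begin{proof}
We may assume $U+\Lambda_{3\rho}\subset\Lambda$. For a cell $Q$, let $Q^+$ be the concentric square of side $3\rho$. Call $z\in Q$ \emph{pivotal} if:
\begin{enumerate}
\item[(i)] for some $l$, three distinct $*$-components of $\{g\ge l\}\cap Q^+$ meet both $\Lambda_K(z)$ and $\partial Q^+$;
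\item[(ii)] $h(w)\ge h(z)+8K-|w-z|$ for all $w\in\partial\Lambda_{K^4}(z)$.
\end{enumerate}

\emph{Step 1: swaps create pivotal sites.} Suppose that $U$ is enclosed and that $z\in U$ is steep and loose. All clusters meeting $\Lambda_{3\rho}(z)$ are then contained in $\Lambda$. Consider the geodesic in the tree of clusters that joins the two paths in the definition of steepness. Each of its clusters separates these paths, so it meets both $\Lambda_K(z)$ and $\partial\Lambda_{3\rho}(z)$.

The geodesic consists of at most two chains of successive children, and along one of them $g$ changes by at least $15$. Across an odd cluster of this chain, $g$ changes either by zero or by twice the sign of that cluster. Which case occurs depends only on the orbit. Take the first five odd clusters with a non-zero change. With conditional probability $2^{-5}$ their signs are $+,-,+,-,+$. The chain then contains three even clusters at some level $l$, separated from each other by clusters at level $l-2$. This gives (i).

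Looseness gives $|(h+\tilde h)(w)-(h+\tilde h)(z)|\le2|w-z|-K^3$ on $\partial\Lambda_{K^4}(z)$, and this bound depends only on the orbit. Since $h=(h+\tilde h)/2+g$, property (ii) holds as soon as $|g(w)-g(z)|\le K^3/4$ for all these $w$. By~\eqref{eq:signs}, $g(w)-g(z)$ is a sum of at most $2K^4+1$ independent signs with coefficients at most $2$. By Hoeffding's inequality, (ii) fails with conditional probability at most $CK^4e^{-K^2/C}$.

So $z$ is pivotal with conditional probability at least $2^{-6}$. For any orbit meeting the event in the lemma, with conditional probability at least $2^{-7}$ there are at least $|U|/(2^7K)$ pivotal sites in $U$. It remains to bound the probability of having this many.

\emph{Step 2: pivotal sites are rare.} Call $z\in Q$ a \emph{trifurcation} if, for some $l$, there is a connected set $Y\subset\Lambda_{K^4}(z)\cap\{g\ge l\}$ such that three $*$-components of $(\{g\ge l\}\cap Q^+)\setminus Y$ are $*$-adjacent to $Y$ and meet $\partial Q^+$.

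Fix $l$, and take trifurcations at level $l$ with disjoint sets $Y$. Their number is at most the number of maximal arcs of $\partial Q^+$ in $\{g\ge l\}$. To see this, contract the sets $Y$ and the arcs, and take a minimal forest joining the arcs within each component. Its leaves are arcs, and each $Y$ has degree at least three. Each arc begins at a step of $g$ from $l-1$ to $l$ along $\partial Q^+$. Summing over $l$, we find at most $CK^8\rho$ trifurcations in $Q$.

If $z$ is pivotal, replace $h$ by $\max\{h,H\}$, where $H(w)=h(z)+8K-|w-z|$. By (ii), this changes $h$ only in $\Lambda_{K^4}(z)$. It adds to $\{g\ge l\}$ the set $Y=\{H\ge\tilde h+2l\}\cap\Lambda_{K^4}(z)$. This set is connected, because $H-\tilde h$ is non-increasing along shortest paths leaving $z$. It contains $\Lambda_K(z)$, because $g(z)\ge l-2K$. So $z$ becomes a trifurcation.

Let $X_Q$ be the number of pivotal sites in $Q$. Given $\tilde h$, and $h$ outside the interior of $Q^+$, the mean of $X_Q$ is therefore at most $C^{K^8}\rho\le\rho^{3/2}$. As $X_Q\le\rho^2$, the conditional mean of $\exp(X_Q/\rho^2)$ is at most $1+2\rho^{-1/2}$. Split the cells into nine classes, each with disjoint squares $Q^+$. Successive conditioning and Markov's inequality give
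\[
\Prob\Big(\sum_{Q\subset U}X_Q\ge n\Big)\le9\exp\big(-n/(9\rho^2)+2|U|\rho^{-5/2}\big).
\]
Take $n=|U|/(2^7K)$.
\end{proof}

We will produce enclosed sets by the following modification.

\begin{lemma}[Cutting]\label{lem:cut}
Let $\Gamma+\Lambda_R\subset\Lambda$. Let $\mathcal A$ be an event on which an even integer $k$, which may depend on the configuration, satisfies
\[
\tilde h(w)\ge h(v)-2k-|w-v|\qquad\text{for all }v\in\Gamma,\ w\in\partial\Lambda_R(v).
\]
Then one can raise $\tilde h$ inside $\Gamma+\Lambda_R$ so that $g\le k$ on $\Gamma$. The image of $\mathcal A$ has probability at least $C^{-|\Gamma+\Lambda_R|}\Prob(\mathcal A)$.
\end{lemma}

\begin{proof}
Replace $\tilde h$ by its maximum with the height functions $h(v)-2k-|\cdot-v|$, $v\in\Gamma$. By the hypothesis and the Lipschitz property, nothing changes outside $\Gamma+\Lambda_R$.
\end{proof}

\subsection{Periodic states of equal slope}

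The next statement belongs to Sheffield's theory~\cite{She}. We include the proof, which is now short.

\begin{proposition}\label{prop:uniq}
Let $\mu\ne\tilde\mu$ be extremal periodic six-vertex Gibbs states with the same slope $s\in(-1,1)^2$. Then both are smooth.
\end{proposition}

\begin{proof}
Sample $h\sim\mu$ and $\tilde h\sim\tilde\mu$ independently. Let $k^+$ be the supremum of the $k$ for which $\{g\ge k\}$ has an infinite component. Let $k^-$ be the infimum of the $k$ for which $\{g\le k\}$ has one. By extremality, the events $\{k^\pm=+\infty\}$ and $\{k^\pm=-\infty\}$ have probability zero or one.

Suppose that $k^+$ is finite, and fix a typical $\tilde h$. Then $k^+$ is unaffected by finite changes of $h$, and increases by one when $2$ is added to $h$. The representative of $h$ with $k^+=0$ is distributed according to a Gibbs state for height functions. So $\mu$ is smooth, and likewise $\tilde\mu$. The same argument applies if $k^-$ is finite.

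Suppose that $k^+=-\infty$. Then all $*$-components of all the sets $\{g>k\}$ are finite. Taking $k$ even and very negative, we see that any given box lies in the swap region of a finite odd cluster. Swapping at the outermost such cluster in $\Lambda$ exchanges the gradients of $h$ and $\tilde h$ in the box. Letting $\Lambda$ increase to $\Z^2$ gives $\mu=\tilde\mu$, a contradiction. The case $k^-=+\infty$ is symmetric.

Finally, suppose that $k^+=+\infty$ and $k^-=-\infty$. Fix $K$ so large that every site is steep and loose with probability at least $3/4$; this is possible by periodicity. Let $U$ be the union of the cells contained in $\Lambda_{n/2}$. With probability at least $1/2$, half of its sites are steep and loose.

Apply Lemma~\ref{lem:cut} in $\Lambda=\Lambda_{2n}$, with $\Gamma=\partial\Lambda_n$, $R=\lfloor\varepsilon n\rfloor$, and $k$ the largest even integer below $\min_{\Lambda_n}g$. Its hypothesis holds with probability tending to one, because $g$ oscillates by $o(n)$ and $s\in(-1,1)^2$. After the cut, $U$ is enclosed. So the event of Lemma~\ref{lem:sparse} has probability at least $C^{-\varepsilon n^2}/4$. For small $\varepsilon$ and large $n$ this contradicts that lemma.
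\end{proof}

\section{A state with a non-extremal slope does not freeze}\label{sec:slope}

\begin{proposition}\label{prop:slope}
An extremal six-vertex Gibbs state with slope $s\in(-1,1)^2$ does not freeze at infinity.
\end{proposition}

Suppose that such a state $\mu$ freezes. Put $u(z)=m(z)-s\cdot z$ and $\varrho=1-\max\{|s_1|,|s_2|\}>0$. By bounded convergence, $u(z)=o(|z|)$. The function $u$ is $2$-Lipschitz and satisfies the maximum principle of Lemma~\ref{lem:max}. Sections~\ref{sec:scale}--\ref{sec:straight} are deterministic, and paths in them are continuous curves in $\R^2$.

\subsection{Choice of the scale}\label{sec:scale}

For arbitrarily large $\ell$, there is a site $z_0$ with $|u(z_0+\ell e_i)-u(z_0)|\ge\varrho\ell-1$. For $j\ge1$ put
\[
\delta_j=\frac{\varrho}{20}\Big(1+\frac1j\Big),\qquad N_j=\max_{z\in\Z^2}\big(|u(z)-u(z_0)|-\delta_j|z-z_0|\big).
\]
The sequence $N_j$ is non-decreasing and bounded, and $N_1\ge\varrho\ell/2$. Let $j$ be the first index with $N_{j+1}\le N_j^{1.001}$. Set
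\[
N=N_j,\qquad\delta=\delta_j,\qquad\delta'=\delta_{j+1},\qquad\gamma=(\delta-\delta')/4 .
\]
Then $j\le C\log\log N$, so $1/\gamma\le C(\log\log N)^2$. We take $\ell$, and hence $N$, large. The following parameters will be used:
\[
M=N^{1.002},\qquad L=\lceil N^{1.03}\rceil,\qquad E=N^{0.85},\qquad\tau=N^{-0.1}.
\]

The maximizer for $N_j$ is within distance $N^{1.001}/\gamma$ of $z_0$. Join it to $z_0$ by a horizontal and a vertical segment. Along one of them, $u$ changes by at least $\delta\cdot\text{length}+N/2$. Exchanging the axes and replacing $h$ by $-h$ if needed, assume that this segment is horizontal and that $u$ is larger at its right end.

Write $w_\theta(x,y)=u(x,y)-\theta x$. Move the origin to a point of the segment where $w_\delta$ equals the average of its values at the ends, and normalize $u(0)=0$. Then
\begin{equation}\label{eq:cone}
|u(z)|\le\delta'|z|+M\qquad(z\in\R^2),
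\end{equation}
and there are $x<0<x'$ with $w_\theta(x,0)\le-N/4$ and $w_\theta(x',0)\ge N/4$ for all $\theta\le\delta$. For $\theta\in[\delta'+\gamma,1]$, \eqref{eq:cone} gives
\begin{equation}\label{eq:sides}
w_\theta(x,y)\le-\gamma x+|y|+M\quad(x\ge0),\qquad w_\theta(x,y)\ge\gamma|x|-|y|-M\quad(x\le0).
\end{equation}
So $w_\theta$ is high far to the left and low far to the right, but near the origin it has a valley followed by a ridge. We first choose this pair to be stable under small changes of $\theta$.

\begin{lemma}\label{lem:fold}
There are $\theta\in[\delta-\gamma,\delta]$ and $\alpha<\beta$ in $[-M/\gamma,M/\gamma]$ with the following properties. Put $w=w_\theta$, $v_-=w(\alpha,0)$ and $v_+=w(\beta,0)$. Then $v_+-v_-\ge N/2$ and, for $|t|\le\tau$,
\begin{equation}\label{eq:stable}
w(x,0)+t(x-\beta)\le v_++E\quad(x\ge\alpha),\qquad w(x,0)+t(x-\alpha)\ge v_--E\quad(x\le\beta).
\end{equation}
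\end{lemma}

\begin{proof}
Let $F(\theta)$ be the maximum of $\log w_\theta(x',0)+\log(-w_\theta(x,0))$ over $x<x'$ with $w_\theta(x,0)<0<w_\theta(x',0)$. By~\eqref{eq:sides}, such pairs lie in $[-M/\gamma,M/\gamma]$, where $|w_\theta(\cdot,0)|\le N^{1.003}$. Also $F\ge2\log(N/4)$ on $[\delta-\gamma,\delta]$.

Choose $\theta$ in this interval to maximize $F(\theta)-N^{0.001}(\theta-\delta+\gamma/2)^2$, and let $(\alpha,\beta)$ attain $F(\theta)$. Then $|\theta-\delta+\gamma/2|\le\gamma/4$. Since $v_+|v_-|\ge N^2/16$, we have $v_+-v_-\ge N/2$ and $v_+,|v_-|\in[N^{0.997},N^{1.003}]$.

Put $\Phi(t)=\log(v_++t\beta)+\log(-v_--t\alpha)$. For $|t|\le\tau$ and some $\lambda$,
\[
\Phi(t)\le F(\theta-t)\le\Phi(0)+\lambda t+N^{0.001}t^2 .
\]
This forces $\lambda=\Phi'(0)$. As $|\Phi''|\le CN^{0.012}$, we get $F(\theta-t)\le\Phi(t)+N^{0.013}t^2$. Testing this on the pair $(\alpha,x)$ gives, for $x>\alpha$,
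\[
w(x,0)+tx\le(v_++t\beta)\exp(N^{0.013}t^2)\le v_++t\beta+E .
\]
The second inequality in~\eqref{eq:stable} follows in the same way from the pair $(x,\beta)$.
\end{proof}

\subsection{A valley and a ridge cannot diverge}

Let $\mathcal S=\R\times[0,L]$. The next lemma is our form of Bernstein's argument.

\begin{lemma}\label{lem:bern}
Let $\vartheta\in[\delta'+\gamma,1]$ and $-L\le\eta_-<\eta<\eta_+\le L$. Assume that
\[
w_\vartheta(x,0)\le\eta_+\quad(x\ge\alpha),\qquad w_\vartheta(x,0)\ge\eta_-\quad(x\le\beta).
\]
Let $f(y)=\eta+qy$ with $|q|\le5$. Suppose that $(\alpha,0)$ is joined to the top of $\mathcal S$ by a path in $\mathcal S\cap\{w_\vartheta<f-E\}$, and that $(\beta,0)$ is joined to it by a path in $\mathcal S\cap\{w_\vartheta>f+E\}$.

Let $\mathcal V$ be the component of $(\alpha,0)$ in $\mathcal S\cap\{w_\vartheta<f\}$, and $\mathcal R$ the component of $(\beta,0)$ in $\mathcal S\cap\{w_\vartheta>f\}$. Then there is $\bar q$ such that
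\[
w_\vartheta\ge\eta_-+\bar qy-2E\ \text{ on }\mathcal V,\qquad w_\vartheta\le\eta_++\bar qy+2E\ \text{ on }\mathcal R .
\]
\end{lemma}

\begin{proof}
The set $\mathcal R$ lies to the right of the first path, and $\mathcal V$ lies to the left of the second. With~\eqref{eq:sides}, this shows that $|x|\le CL/\gamma$ on both sets. Let $\eta_++q^+L$ be the maximum of $w_\vartheta$ on the top of $\mathcal R$, and $\eta_-+q^-L$ its minimum on the top of $\mathcal V$. Then $|q^\pm|\le C/\gamma$. By the maximum principle,
\[
w_\vartheta\le\eta_++q^+y+E\ \text{ on }\mathcal R,\qquad w_\vartheta\ge\eta_-+q^-y-E\ \text{ on }\mathcal V .
\]
It suffices to prove $(q^+-q^-)L\le E$. Assume the contrary.

Let $Y_n=2^nL$, $X_n=CY_n/\gamma^2$ and $\Omega_n=[-X_n,X_n]\times[0,2Y_n]$. Here $C$ is so large that, by~\eqref{eq:sides}, $w_\vartheta$ lies above all the affine functions considered below on the left side of $\Omega_n$, and below them on its right side. Let $\varepsilon_n=CX_n^{0.6}$ be the error of the maximum principle in $\Omega_n$. Put
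\[
q_0^\pm=q^\pm,\qquad q_{n+1}^\pm=q_n^\pm\mp2\varepsilon_n/Y_n .
\]
The total change in these slopes is at most $N^{-0.4}<E/(4L)$. Hence their limits satisfy $q_\infty^+>q_\infty^-$. Using the margin $E$ along the two given paths, we also have $\eta_-+q_\infty^-y\le f(y)\le\eta_++q_\infty^+y$ on $[0,L]$.

We build a \emph{high path} from $(\beta,0)$. It first runs inside $\mathcal R$ to a maximizer on the top of $\mathcal S$. Suppose that it has reached a point at height $Y_n$ where $w_\vartheta\ge\eta_++q_n^+Y_n$. By the maximum principle, the component of this point in $\Omega_n\cap\{w_\vartheta>\eta_++q_{n+1}^+y\}$ meets $\partial\Omega_n$. It cannot meet the right side, or the axis at $x\ge\alpha$. Follow it until it first hits $\partial\Omega_n$. If it hits the top, continue with $n+1$. Otherwise end the path on the axis at some $x<\alpha$, going down the left side of $\Omega_n$ if necessary.

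Build a \emph{low path} from $(\alpha,0)$ symmetrically. It either goes up forever or ends on the axis at some $x>\beta$. By the inequalities on $q_\infty^\pm$, the two paths are disjoint. If the high path ended on the axis, it would trap the low path, and conversely. So both go up forever.

Let $z_n$ and $z_n'$ be the first points of the low and the high path at height $Y_n$, for $n\ge1$. By planarity, $z_n$ is to the left of $z_n'$. Since $\vartheta>0$,
\[
u(z_n')-u(z_n)\ge w_\vartheta(z_n')-w_\vartheta(z_n)\ge(q_\infty^+-q_\infty^-)Y_n .
\]
For fixed $N$ we have $|z_n|+|z_n'|=O(Y_n)$, so this contradicts $u(z)=o(|z|)$.
\end{proof}

\subsection{A straight and narrow ridge}\label{sec:straight}

We keep the notation of Lemma~\ref{lem:fold} and put $d=\beta-\alpha$.

\begin{lemma}\label{lem:ridge}
There are a number $\nu$ with $|\nu|\le1/\gamma$, and an affine function whose gradient $p$ satisfies $|p_1|,|p_2|\le1-\gamma/2$, with the following properties. Let $\varphi$ be $m$ minus this function, and let $\hat x=x-\alpha-\nu y$.
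\begin{enumerate}
\item On $V=\mathcal S\cap\{\hat x=0\}$, we have $|\varphi|\le N^{0.96}$.
\item On $V'=\mathcal S\cap\{\hat x=d\}$, we have $\varphi\ge N/2+\gamma d-N^{0.96}$.
\item The component $\mathcal T$ of $V'$ in $\mathcal S\cap\{\varphi>N/20\}$ is contained in $\{0<\hat x<N^{1.003}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the valley and the ridge cross $\mathcal S$.} Let
\[
I=\{x\le\beta:w(x,0)<v_-+E\},\qquad I'=\{x\ge\alpha:w(x,0)>v_+-E\}.
\]
By~\eqref{eq:stable}, these sets lie within $2E/\tau=2N^{0.95}$ of $\alpha$ and of $\beta$, respectively. Paths that start from them can thus be joined to $(\alpha,0)$ and $(\beta,0)$ along the axis, where $w$ changes by $o(N)$. We do so whenever we apply Lemma~\ref{lem:bern} or planarity.

Let $\mathcal H^\pm$ be the set of $q$ for which some path in $(\pm\mathcal S)\cap\{w>v_+-E+qy\}$ goes from $I'$ to height $\pm L$, or to the axis at $x<\alpha$. Let $\mathcal L^\pm$ be the set of $q$ for which some path in $(\pm\mathcal S)\cap\{w<v_-+E+qy\}$ goes from $I$ to height $\pm L$, or to the axis at $x>\beta$.

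The sets $\mathcal H^+$ and $\mathcal L^-$ are closed under decreasing $q$, and vertical paths show that they contain $-1-s_2$. Similarly, $\mathcal H^-$ and $\mathcal L^+$ are closed under increasing $q$ and contain $1-s_2$.

For $|q|\le3$, apply the maximum principle to the component of $(\beta,0)$ in $\{w>v_+-E+qy\}$ inside $[-CL/\gamma,CL/\gamma]\times[-L,L]$. It gives a path to height $\pm L$ or to the axis at $x<\alpha$. Stop the path when it first gets there; its last earlier visit to the axis is in $I'$. Hence $\mathcal H^+\cup\mathcal H^-=\R$, and likewise $\mathcal L^+\cup\mathcal L^-=\R$. This means
\[
\inf\mathcal H^-\le\sup\mathcal H^+,\qquad\inf\mathcal L^+\le\sup\mathcal L^- .
\]

Put $\kappa=10E/L$. We claim that $\sup\mathcal H^+\le\inf\mathcal L^++\kappa$. Otherwise there are $q'\in\mathcal H^+$ and $q''\in\mathcal L^+$ in $[-3,3]$ with $q'=q''+\kappa$. The corresponding paths are disjoint. So neither can end on the axis, and both reach height $L$. Apply Lemma~\ref{lem:bern} with $\eta_\pm=v_\pm\pm E$ and $f=(v_++v_-)/2+q''y$. At the ends of the two paths it gives $(q'-q'')L\le8E$, a contradiction. Reflecting in the axis, we also get $\sup\mathcal L^-\le\inf\mathcal H^-+\kappa$.

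Together, these inequalities show that $q:=\sup\mathcal H^+$ is within $\kappa$ of $\inf\mathcal L^+$. In particular $|s_2+q|\le1+\kappa$. As $q-\kappa\in\mathcal H^+$ and $q+2\kappa\in\mathcal L^+$, there are paths $P$ from $I$ and $P'$ from $I'$ in $\mathcal S$ with
\begin{equation}\label{eq:paths}
w\le v_-+qy+CE\ \text{ on }P,\qquad w\ge v_++qy-CE\ \text{ on }P'.
\end{equation}
They are disjoint, so both reach height $L$.

\emph{Step 2: the paths are straight.} On both paths $|x|\le CL/\gamma$, so $\tau|x|=o(N)$. For $t=\pm\tau$, we can therefore apply Lemma~\ref{lem:bern} to these paths with
\[
\vartheta=\theta-t,\qquad\eta_+=v_++t\beta+E,\qquad\eta_-=v_-+t\alpha-E,\qquad f=(v_++v_-)/2+qy .
\]
Its hypothesis on the axis is~\eqref{eq:stable}. Write the resulting $\bar q$ as $q+t\nu_t$. Comparing with~\eqref{eq:paths}, we get
\[
t(x-\beta-\nu_ty)\le CE\ \text{ on }P',\qquad t(x-\alpha-\nu_ty)\ge-CE\ \text{ on }P .
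\]
At height $L$, these four inequalities give $|\nu_\tau-\nu_{-\tau}|L\le CE/\tau$. Put $\nu=\nu_\tau$. Then $P$ and $P'$ lie within horizontal distance $CE/\tau$ of $V$ and $V'$. The bounds of Lemma~\ref{lem:bern} now show that~\eqref{eq:paths} is sharp up to $CE$. Since the paths visit every height and $w$ is Lipschitz,
\begin{equation}\label{eq:lines}
|w-v_--qy|\le CN^{0.95}\ \text{ on }V,\qquad|w-v_+-qy|\le CN^{0.95}\ \text{ on }V'.
\end{equation}
Define $\varphi=w-v_--qy+\gamma\hat x$, so that $p=s+(\theta-\gamma,\ q+\gamma\nu)$. Items 1 and 2 follow.

\emph{Step 3: the gradient $p$.} Clearly $|p_1|\le1-\varrho/2$. Comparing~\eqref{eq:lines} with~\eqref{eq:cone} at the top of $V'$ gives
\[
|\theta\nu+q|\le\delta'(1+|\nu|)+N^{-0.02}.
\]
Assume $\nu\ge0$; the other case is symmetric. Since $\theta\ge\delta'+3\gamma$, we get $q+3\gamma\nu\le\varrho/5$. This gives $\gamma\nu\le1$ and $p_2\le1-\varrho/2$. If $\nu\le1$, then $q\ge-\varrho/2$, so $p_2\ge-1+\varrho/2$. If $\nu>1$, then $p_2\ge-1-\kappa+\gamma\ge-1+\gamma/2$.

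\emph{Step 4: the ridge is narrow.} Let $\vartheta=\theta-2\gamma\ge\delta'+\gamma$, and put
\[
\psi=\varphi+\gamma\hat x=w_\vartheta-(q+2\gamma\nu)y-v_--2\gamma\alpha .
\]
Apply Lemma~\ref{lem:bern} to the paths $V$ and $V'$, with $f$ defined by $w_\vartheta-f=\psi-N/20$. Take $\eta_+=\max_{x\ge\alpha}w_\vartheta(x,0)$ and $\eta_-=\min_{x\le\beta}w_\vartheta(x,0)$. Both are $O(M/\gamma)$ by~\eqref{eq:sides}.

At the top of $V$, the lemma gives $\bar qL\le(q+2\gamma\nu)L+CM/\gamma$. Hence $\psi\le CM/\gamma$ on $\mathcal R$. The set $\mathcal T$ does not meet $V$, so on $\mathcal T$ we have $\hat x>0$ and $\psi>\varphi>N/20$. Thus $\mathcal T\subset\mathcal R$, and $\gamma\hat x\le\psi\le CM/\gamma$ on $\mathcal T$. This proves item 3.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:slope}}

Sample $h\sim\mu$ and $\tilde h\sim\pi_p$ independently, and let $\Lambda$ be the box of radius $N^{1.04}$ around the origin. By~\eqref{eq:conc}, with probability tending to one, all increments of $h$ and of $\tilde h$ in $\Lambda$ are within $N^{0.6}$ of their means. On this event $2g=\varphi+\zeta+O(N^{0.6})$ in $\Lambda$, for a random constant $\zeta$. Let $K=\lceil C/\gamma\rceil$ with $C$ large, so that $\rho=N^{o(1)}$.

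\emph{Many steep sites.} Consider the heights $b_i=L/4+iN/500$ in $[L/4,3L/4]$. Let $(a_i',b_i)\in V'$, and let $a_i$ be the last point before $a_i'$ with $\varphi(a_i,b_i)=N/5$. Put
\[
Q_i=[a_i,a_i']\times[b_i,b_i+N/1000],\qquad d_i=a_i'-a_i\in[N/10,d].
\]
By Lemma~\ref{lem:ridge} and the Lipschitz property, $\varphi>N/6$ on $Q_i$. Moreover, the minimum of $g$ on the right side of $Q_i$ exceeds its maximum on the left side by more than $\gamma d_i/2+2$.

For each level $l$ strictly between these two values, let $A_l$ be the set of sites joined to the right side inside $Q_i\cap\{g\ge l\}$. Consider the component of the left side in the complement of $A_l$. Its boundary is a dual path from the bottom to the top of $Q_i$. This dual path is lined by a $*$-path with $g=l$ and a $*$-path with $g=l-1$.

Fix a row at distance at least $4\rho$ from the top and bottom of $Q_i$, and let $z_l$ be the leftmost site of $A_l$ in it. The dual path passes next to $z_l$. So both $\{g\ge l-1\}$ and $\{g\le l\}$ contain paths from within distance one of $z_l$ to the top of $Q_i$. Consequently $z_l$ is steep whenever $|z_{l+32}-z_l|\le K/2$. The sites $z_l$ move strictly to the right as $l$ grows, so this fails for at most $64d_i/K$ values of $l$. Hence $Q_i$ contains at least $\gamma|Q_i|/5$ steep sites.

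Let $U$ be the union of the cells that meet the rectangles $Q_i$. Then $LN/C\le|U|\le2\sum_i|Q_i|$. By~\eqref{eq:conc} and $|p_1|,|p_2|\le1-\gamma/2$, a given site fails to be loose with probability at most $CK^4e^{-K^2/20}\le\gamma/1000$. By Markov's inequality, with probability at least $1/2$ all of the above holds and at least $|U|/K$ sites of $U$ are steep and loose.

\emph{Enclosing them.} Choose an even $k$ with $|2k-\zeta-N/10|\le2$. Then $g>k$ on $U+\Lambda_{3\rho}$. Every $*$-path in $\mathcal S\cap\{g>k\}$ that starts in this set stays in $\mathcal T$.

Let $\Gamma$ consist of the sites at heights $0$ and $L$ with $0\le\hat x\le N^{1.003}$, and let $R=\lceil N^{1.004}\rceil$. On $\Gamma$ we have $2(g-k)\le3N^{1.003}$. For $v\in\Gamma$ and $z\in\partial\Lambda_R(v)$,
\[
\tilde h(z)-\tilde h(v)+|z-v|\ge\gamma R/2-N^{0.6}\ge3N^{1.003}.
\]
So Lemma~\ref{lem:cut} applies. It changes nothing in $U+\Lambda_{3\rho}$, and after the cut $U$ is enclosed.

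The event of Lemma~\ref{lem:sparse} therefore has probability at least $\exp(-CN^{2.008})$. That lemma bounds the same probability by $\exp(-N^{2.03-o(1)})$. This is a contradiction for large $N$. \qed

\section{Proofs of Theorems~\ref{thm:heights} and~\ref{thm:arrows}}

Every Gibbs state of slope $s$ is a mixture of extremal states of slope $s$, since having slope $s$ is a tail event. The gradient of an extremal Gibbs state for height functions is an extremal six-vertex Gibbs state. Hence, by Proposition~\ref{prop:slope}, an extremal state of either kind with slope in $(-1,1)^2$ does not freeze. By~\eqref{eq:NF} and Proposition~\ref{prop:per}, an extremal state that does not freeze is periodic.

\begin{proof}[Proof of Theorem~\ref{thm:heights}]
By these remarks, it suffices to treat an extremal periodic $\mu$. For $a+b\le c$, apply~\cite[Theorem 2]{GP}.

Let $c<a+b$. For even sites $z$, the heights $h(z)$ and $h(0)$ have the same law and a bounded difference, so $m(z)=0$. By~\eqref{eq:conc}, the gradient of $\mu$ has slope zero. It is smooth, so it differs from the non-smooth state of slope zero given by~\cite{GL}. Both states are extremal and periodic, which contradicts Proposition~\ref{prop:uniq}.
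\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arrows}]
Let $s\in(-1,1)^2$. The state $\pi_s$ has slope $s$, so extremal states of slope $s$ exist, and they are all periodic. If there is more than one, then each is smooth by Proposition~\ref{prop:uniq}. Theorem~\ref{thm:heights} then gives $a+b<c$ and $s=0$, and shows that each is one of the two flat states. This proves item 1.

Now let $\mu$ be extremal and not freeze at infinity. It is periodic, so $m(z)=s\cdot z+O(1)$ for some $s$. As $\mu$ does not freeze, $s\in(-1,1)^2$. By~\eqref{eq:conc}, $\mu$ has slope $s$. This proves item 2.
\end{proof}

\section{Discussion and open questions}

{\bf States that freeze at infinity.} We have not classified these states, and our argument does not show that their frozen regions are macroscopic. For $a=b=c$, Chandgotia, Peled, Sheffield and Tassy~\cite{CPST} ask whether every extremal Gibbs state for height functions is almost frozen. Theorem~\ref{thm:heights} gives a conclusion of the same kind, but we do not claim that it answers their question. A natural strengthening of our dichotomy is the following.

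\begin{question}
Does every extremal Gibbs state that freezes at infinity satisfy $\limsup_{|z|\to\infty}|h(z)|/|z|=1$?
\end{question}

{\bf Weights without positive association.} The star--triangle relation is available in the whole disordered phase. However, we use $\max\{a,b\}\le c$ in the concentration estimate, in the bound on influences, and in the swaps.

\begin{question}
Does Theorem~\ref{thm:arrows} hold for $|a-b|<c<\max\{a,b\}$?
\end{question}

\end{document}
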